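# Pure states that are multiplicative on no masa

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kadison and Singer asked in 1959 whether every pure state on $B(H)$ is multiplicative on some maximal abelian self-adjoint subalgebra (masa). Akemann and Weaver gave a counterexample assuming the continuum hypothesis. We give a counterexample in ZFC alone, on every Hilbert space of dimension at least $\beth_\omega$. On separable Hilbert space we give one assuming only $\mathfrak d=\mathfrak c$. We also classify the countably additive pure states of all von Neumann algebras, answering a question of Blecher and Weaver.

## 1. Introduction

Two questions of Kadison and Singer [KS] concern the relation between pure states of $B(H)$ and masas. The first asks whether pure states of an atomic masa extend uniquely. Marcus, Spielman and Srivastava [MSS] proved that they do, and Blecher and Weaver [BW] extended this to arbitrary dimension. The second is:

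> Is every pure state on $B(H)$ multiplicative on some masa?

Anderson [An] conjectured more: every pure state is *diagonalizable*, that is, an ultrafilter limit of the vector states of an orthonormal basis. The best previous results, all for separable $H$, are these.

- Akemann and Weaver [AW] answered the question negatively under the continuum hypothesis (CH).
- Farah and Weaver refuted Anderson's conjecture under weaker hypotheses, such as $\mathrm{cov}(\mathcal M)=\mathfrak c$. See [Fa, §12.5], and also Smythe [Sm].
- Koszmider [Ko] refuted Anderson's conjecture in ZFC. His state is multiplicative on no *atomic* masa. He left open whether it can be multiplicative on a nonatomic one.

To my knowledge, no ZFC counterexample to the question was known in any dimension. Nonatomic masas are a real obstacle: Proposition 5.3 shows that a state produced by Koszmider's construction can be multiplicative on one.

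**Theorem A (ZFC).** *If $\dim H\ge\beth_\omega$, then $B(H)$ has a pure state that is not multiplicative on any masa.*

Here $\beth_0=\aleph_0$, $\beth_{n+1}=2^{\beth_n}$ and $\beth_\omega=\sup_n\beth_n$. Write $\mathfrak c=2^{\aleph_0}$, and let $\mathfrak d$ be the least size of a family in $\mathbb N^{\mathbb N}$ that is cofinal under eventual domination.

**Theorem B.** *If $\mathfrak d=\mathfrak c$, then $B(\ell^2)$ has a pure state that is not multiplicative on any masa.*

The hypothesis follows from each of CH, Martin's axiom and $\mathrm{cov}(\mathcal M)=\mathfrak c$. It also holds in the Laver, Mathias and Miller models, where all three fail [Bl]. **I do not settle the separable case in ZFC alone.**

Blecher and Weaver had to work around the failure of Anderson's conjecture in their study of countably additive pure states. They asked whether a nonatomic von Neumann algebra can have such a state [BW, §7]. For these states the conjecture is true, in every von Neumann algebra.

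**Theorem C (ZFC).** *A state $\varphi$ on a von Neumann algebra $M$ is pure and countably additive if and only if there are mutually orthogonal minimal projections $(e_\alpha)_{\alpha\in X}$ and a countably complete ultrafilter $\mathcal V$ on $X$, possibly principal, such that*
$$\varphi(x)=\lim_{\alpha\to\mathcal V}\omega_\alpha(x),\qquad\text{where } e_\alpha xe_\alpha=\omega_\alpha(x)e_\alpha .$$
*In particular, a nonatomic von Neumann algebra has no countably additive pure state.*

The main new ingredient in Theorem A is a unital completely positive map $\Phi:B(H)\to B(\ell^2)$ with two properties. It pulls pure states back to pure states, and it annihilates a self-adjoint unitary of the nonatomic part of *every* masa. We combine it with Koszmider's tensor product projections.

## 2. Preliminaries

A *symmetry* is a self-adjoint unitary. For an infinite cardinal $\tau$, let $\Omega_\tau=\{-1,1\}^\tau$ with its product probability measure and coordinate functions $r_\gamma$. Every $f\in L^1(\Omega_\tau)$ depends on only countably many coordinates. If $f$ does not depend on $\gamma$, then $\int fr_\gamma=0$.

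We use the following known facts.

**(F1)** The states vanishing on a given set of positive elements form a weak\* compact face. If it is nonempty, it contains a pure state. If $p$ is a projection and $\psi$ is a state with $\psi(p)=1$, then $\psi(x)=\psi(pxp)$.

**(F2)** Let $D\subseteq B(H)$ be a masa. We always write $1-z$ for the sum of its minimal projections. Then $D(1-z)$ is the diagonal algebra of an orthonormal basis $(e_j)$ of $(1-z)H$. By Maharam's theorem [Ma], $z$ is a sum of orthogonal projections $z_j\in D$ such that $Dz_j$ on $z_jH$ is unitarily equivalent to $L^\infty(\Omega_{\tau_j})$ on $L^2(\Omega_{\tau_j})$, with $\tau_j$ infinite. If $H$ is separable and $z\neq0$, one summand with $\tau=\aleph_0$ suffices.

**(F3)** If a state $\psi$ on $B(H)$ is multiplicative on $D$ and $\psi(z)=0$, then $\psi$ is an ultrafilter limit of the vector states of $(e_j)$ ([MSS] and [BW, Theorem 5.1]). Hence $\psi(T)\le\sup_j\langle Te_j,e_j\rangle$ for $T\ge0$.

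**(F4)** A positive functional on a von Neumann algebra is the sum of a normal and a singular positive functional. If $\sigma$ is positive and singular, every nonzero projection dominates a nonzero $\sigma$-null projection [Ta, III.2.14, III.3.8].

### Koszmider's projections

We need a quantitative form of the construction in [Ko].

For each $d$, fix a set $Y_d$ of $\lfloor e^{d/1600}\rfloor$ unit vectors in $\mathbb C^d$ whose pairwise inner products have modulus at most $1/20$. Such a set exists: by Hoeffding's inequality, two independent random vectors with entries $\pm d^{-1/2}$ violate the bound with probability at most $2e^{-d/800}$.

Put $\Lambda_k(d)=2^{2k+4}d^{2^k}$. Call a sequence $(d_k)_{k\ge1}$ *admissible* if, for all $k$,
$$|Y_{d_k}|>\Lambda_k(d_k)\qquad\text{and}\qquad d_k\ge 2^k+\sum_{l<k}d_l^{2^l}.$$
Given the earlier terms, every sufficiently large $d_k$ satisfies both conditions.

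For an admissible sequence, let
$$K_k=\bigotimes_{s\in\{0,1\}^k}\mathbb C^{d_k},\qquad K=\bigoplus_{k\ge1}K_k,$$
and let $P_k$ be the projection onto $K_k$. For $y\in Y_{d_k}$, let $Q_k(s,y)\le P_k$ act as the projection onto $\mathbb Cy$ in factor $s$ and as the identity in the other factors. For $x\in\{0,1\}^{\mathbb N}$ and a partial function $v$ with $v(k)\in Y_{d_k}$, put
$$Q(x,v)=\sum_{k\in\operatorname{dom}v}Q_k(x|k,v(k)).$$
Distinct sequences $x$ eventually select distinct tensor factors. This gives:

**(I)** If $x_1,\dots,x_m$ are distinct, then for all sufficiently large $k\in\bigcap_i\operatorname{dom}v_i$, the ranges of the $Q(x_i,v_i)$ share a subspace of $K_k$ of dimension $d_k^{2^k-m}$.

**Lemma 2.1.** *Let $(f_j)$ be a family in $K$ with $\sum_j|\langle\xi,f_j\rangle|^2\le\|\xi\|^2$ for all $\xi$. There are sets $B_k\subseteq Y_{d_k}$ with $|B_k|\le\Lambda_k(d_k)$ such that, whenever $v(k)\notin B_k$ for all $k\in\operatorname{dom}v$,*
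$$\|Q(x,v)f_j\|^2\le\tfrac12\qquad\text{for all $x$ and $j$.}$$

*Proof.* We have $\|f_j\|\le1$ and $\sum_j\|P_kf_j\|^2\le\dim K_k$. So at most $2^{k+2}\dim K_k$ indices $j$ satisfy $\|P_kf_j\|^2>2^{-k-2}$. Put $y$ in $B_k$ if, for one of these $j$ and some $s$,
$$\|Q_k(s,y)f_j\|^2>\tfrac14\|P_kf_j\|^2 .$$
The Gram matrix of five members of $Y_{d_k}$ has norm at most $6/5<5/4$, and so does the sum of their rank-one projections. Each pair $(j,s)$ therefore contributes at most four vectors. Hence $|B_k|\le\Lambda_k(d_k)$. If $v$ avoids these sets, then
$$\|Q(x,v)f_j\|^2\le\sum_{k\ge1}\big(\tfrac14\|P_kf_j\|^2+2^{-k-2}\big)\le\tfrac12.\qquad\square$$

## 3. An ultrafilter on $\beth_\omega$

Let $\kappa=\beth_\omega$ and $\lambda_n=(\beth_{n+2})^+$ for $n\ge0$. These cardinals are regular, exceed $\mathfrak c^+$, and increase to $\kappa$. Put $\lambda_{-1}=0$ and $I_n=[\lambda_{n-1},\lambda_n)$. For $\alpha<\kappa$, define $n(\alpha)$ by $\alpha\in I_{n(\alpha)}$.

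Let $\mathcal C$ be the filter of sets $A\subseteq\kappa$ such that $A\cap\lambda_n$ contains a closed unbounded (club) subset of $\lambda_n$ for all but finitely many $n$. Note that $n(\alpha)\to\infty$ along $\mathcal C$.

Call $A$ *positive* if it meets every member of $\mathcal C$. Equivalently, $A\cap I_n$ is stationary in $\lambda_n$ for infinitely many $n$.

**Lemma 3.1.** *Let $(J_\alpha)_{\alpha<\kappa}$ be countable sets, and put $\deg j=|\{\alpha:j\in J_\alpha\}|$. There is $A\in\mathcal C$ with the following property. If $\alpha\in A$, $j\in J_\alpha$ and $\deg j<\lambda_{n(\alpha)}$, then $j\notin J_\beta$ for all $\beta\in A\setminus\{\alpha\}$.*

*Proof.* For $\delta<\lambda_n$, let $f_n(\delta)$ be the supremum of the ordinals $\gamma+1$ such that $\gamma<\lambda_n$ and $J_\gamma\cap J_\delta$ contains an element of degree less than $\lambda_n$. Regularity gives $f_n(\delta)<\lambda_n$. Hence
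$$A_n=\{\gamma\in I_n:f_n(\delta)\le\gamma\text{ for all }\delta<\gamma\}$$
contains a club. Let $A=\bigcup_n A_n$.

Suppose $\alpha,\beta,j$ violate the conclusion. Put $\gamma=\max(\alpha,\beta)$, $\delta=\min(\alpha,\beta)$ and $n=n(\gamma)$. Then $\deg j<\lambda_n$, so $\gamma+1\le f_n(\delta)\le\gamma$, a contradiction. $\square$

**Proposition 3.2.** *There is an ultrafilter $\mathcal U\supseteq\mathcal C$ with the following property. Suppose $S_\alpha\subseteq\kappa$ is countable for each $\alpha<\kappa$, and $m:\kappa\to\mathbb N$ tends to infinity along $\mathcal U$. Then there is $b\in\prod_kI_k$ such that*
$$G_b=\{\alpha:b(k)\notin S_\alpha\text{ for all }k\ge m(\alpha)\}\in\mathcal U.$$

*Proof.* Fix injections $i_k:\mathcal P(\beth_k)\to I_k$. Let $\mathcal B$ consist of the functions $k\mapsto i_k(X\cap\beth_k)$, for $X\subseteq\kappa$. Then $|\mathcal B|=2^\kappa$, and the ranges of distinct members have finite intersection. Consequently, a countable set has infinite intersection with the ranges of at most $\mathfrak c$ members of $\mathcal B$.

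*Claim.* Fix $(S_\alpha)$, a function $m$, and a set $A$ such that $A\cap\{m\ge t\}$ is positive for every $t$. Then $A\cap G_b$ is positive for all but at most $\mathfrak c$ members $b$ of $\mathcal B$.

Suppose not. By the pigeonhole principle there are $n_0$ and $\mathcal B_0\subseteq\mathcal B$ of size $\mathfrak c^+$ such that $A\cap G_b\cap I_n$ is nonstationary for all $b\in\mathcal B_0$ and $n\ge n_0$. Given $t$, choose $n\ge n_0$ with $A\cap\{m\ge t\}\cap I_n$ stationary. Since $\lambda_n>\mathfrak c^+$, this set contains a point $\alpha_t$ outside $\bigcup_{b\in\mathcal B_0}G_b$.

For every $b\in\mathcal B_0$ and every $t$, there is then $k\ge t$ with $b(k)\in S_{\alpha_t}$. So the countable set $\bigcup_tS_{\alpha_t}$ has infinite intersection with $\mathfrak c^+$ of the ranges. This contradiction proves the claim.

There are $2^\kappa$ pairs $((S_\alpha),m)$. Enumerate them in type $2^\kappa$. We build increasing families $\mathcal G_\xi$ of positive sets, closed under finite intersections, with $|\mathcal G_\xi|\le|\xi|+\aleph_0$. Start with $\{\kappa\}$ and take unions at limits. At stage $\xi$, consider the $\xi$-th pair.

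- If $A\cap\{m\ge t\}$ is not positive for some $A\in\mathcal G_\xi$ and some $t$, do nothing. In this case $m$ cannot tend to infinity along an ultrafilter containing $\mathcal C\cup\mathcal G_\xi$.
- Otherwise apply the claim to every $A\in\mathcal G_\xi$. It excludes at most $\mathfrak c\cdot|\mathcal G_\xi|<2^\kappa$ members of $\mathcal B$. Choose $b$ not excluded, and adjoin all the sets $A\cap G_b$.

Any ultrafilter containing $\mathcal C$ and all the $\mathcal G_\xi$ is as required. $\square$

Fix such an ultrafilter $\mathcal U$.

**Lemma 3.3.** *For $l\in\mathbb N$ and $\alpha<\kappa$, let $\mu^l_\alpha$ be a normal positive functional of norm at most one on $R=L^\infty(\Omega_\kappa)$. There is a symmetry $u\in R$ with $\lim_{\mathcal U}\mu^l_\alpha(u)=0$ for every $l$.*

*Proof.* Write the weak\* limit $\lim_{\mathcal U}\mu^l_\alpha$ as $\nu^l+\sigma^l$, with $\nu^l$ normal and $\sigma^l$ singular. Apply (F4) to $\sum_l2^{-l}\sigma^l$. Since $R$ is $\sigma$-finite, there are orthogonal projections $E_0,E_1,\dots$ with sum $1$ on which every $\sigma^l$ vanishes. Put $F_t=\sum_{k<t}E_k$. Let $\Gamma$ be a countable set of coordinates on which all the $E_k$ and the densities of all the $\nu^l$ depend.

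Let $m(\alpha)$ be the largest $m\le n(\alpha)$ such that
$$|\mu^l_\alpha(F_m)-\nu^l(F_m)|\le2^{-m}\qquad\text{for all }l\le m.$$
The value $m=0$ always qualifies. Each fixed $m$ qualifies for $\mathcal U$-almost all $\alpha$. Thus $m(\alpha)\to\infty$ along $\mathcal U$.

Let $S_\alpha\supseteq\Gamma$ be a countable set of coordinates on which the densities of all the $\mu^l_\alpha$ depend. Take $b$ from Proposition 3.2. Since $G_b\ne\emptyset$, only finitely many $b(k)$ lie in $\Gamma$. Replace these by points outside $\Gamma$. Because $m(\alpha)\to\infty$, we still have $G_b\in\mathcal U$. Define
$$u=\sum_kE_k\,r_{b(k)}.$$

For each $t$, we have $\lim_{\mathcal U}\mu_\alpha^l(uF_t)=\nu^l(uF_t)=0$, since no $b(k)$ lies in $\Gamma$. For $\alpha\in G_b$ and $k\ge m(\alpha)$, we have $\mu^l_\alpha(E_kr_{b(k)})=0$. So normality gives $\mu^l_\alpha(u(1-F_{m(\alpha)}))=0$. If also $m(\alpha)\ge\max(t,l)$, then
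$$\begin{aligned}|\mu^l_\alpha(u)|&\le|\mu^l_\alpha(uF_t)|+\mu_\alpha^l(F_{m(\alpha)}-F_t)\\&\le|\mu^l_\alpha(uF_t)|+\nu^l(1)+2^{-m(\alpha)}-\mu^l_\alpha(F_t).\end{aligned}$$
Therefore $\lim_{\mathcal U}|\mu^l_\alpha(u)|\le\nu^l(1-F_t)$. The right side tends to zero as $t\to\infty$. $\square$

## 4. Proof of Theorem A

Fix an admissible sequence and its separable space $K$. Since $\dim H\ge\kappa$, there are isometries $V_\alpha:K\to H$, for $\alpha<\kappa$, with mutually orthogonal ranges. Define
$$\Phi(T)=\lim_{\alpha\to\mathcal U}V_\alpha^*TV_\alpha,\qquad \iota(a)=\sum_\alpha V_\alpha aV_\alpha^*,$$
where the limit is in the weak operator topology. Then $\Phi:B(H)\to B(K)$ is unital and completely positive, $\iota$ is a \*-homomorphism, and $\Phi\iota=\mathrm{id}$.

**Lemma 4.1.** *If $\rho$ is a pure state on $B(K)$, then $\rho\circ\Phi$ is pure.*

*Proof.* Suppose $\rho\circ\Phi=(\psi_1+\psi_2)/2$ for states $\psi_1,\psi_2$. Fix $T\in B(H)$ and $\varepsilon>0$. Put
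$$J_\alpha=\{\alpha\}\cup\{\beta:V_\beta^*TV_\alpha\ne0\text{ or }V_\alpha^*TV_\beta\ne0\}.$$
These sets are countable because $K$ is separable. By symmetry all degrees are countable. Lemma 3.1 gives $A\in\mathcal U$ with $V_\beta^*TV_\alpha=0$ for distinct $\alpha,\beta\in A$.

Let $\pi_m=\sum_{k\le m}P_k$, with $\pi_0=0$. Let $m(\alpha)$ be the largest $m\le n(\alpha)$ such that
$$\|\pi_m(V_\alpha^*TV_\alpha-\Phi(T))\pi_m\|\le\varepsilon.$$
Each $\pi_m$ has finite rank, so $m(\alpha)\to\infty$ along $\mathcal U$. The projection $p=\sum_{\alpha\in A}V_\alpha\pi_{m(\alpha)}V_\alpha^*$ thus satisfies
$$\Phi(p)=1,\qquad\|p(T-\iota\Phi(T))p\|\le\varepsilon.$$
It follows that $\psi_i(p)=1$ and $|\psi_i(T)-\psi_i(\iota\Phi(T))|\le\varepsilon$. Hence $\psi_i=\psi_i\circ\iota\circ\Phi$. The states $\psi_i\circ\iota$ average to $\rho$, so both equal $\rho$. Therefore $\psi_i=\rho\circ\Phi$. $\square$

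**Lemma 4.2.** *Every masa $D\subseteq B(H)$ contains a self-adjoint $u$ with $u^2=z$ and $\Phi(u)=0$.*

*Proof.* Use the decomposition (F2). Let $(\xi_l)$ be a dense sequence in the unit ball of $K$.

*Summands with $\tau_j\ge\kappa$.* Let $z'$ be the sum of these $z_j$. Let $f\in L^\infty(\Omega_\kappa)$ act on each such summand as a function of the first $\kappa$ coordinates. This defines a normal \*-homomorphism $\theta$ into $D$ with $\theta(1)=z'$. Apply Lemma 3.3 to
$$\mu^l_\alpha(f)=\langle\theta(f)V_\alpha\xi_l,V_\alpha\xi_l\rangle.$$
The image $u'$ of the resulting symmetry satisfies $u'^2=z'$ and $\Phi(u')=0$.

*Summands with $\tau_j<\kappa$.* Let $J$ be the set of these indices, and put $J_\alpha=\{j\in J:z_jV_\alpha\ne0\}$. Each $J_\alpha$ is countable. The space $z_jH$ has dimension $\tau_j$, and each of its basis vectors is orthogonal to all but countably many $V_\alpha K$. Hence $\deg j\le\tau_j$. Take $A$ from Lemma 3.1.

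Choose countable sets $S_\alpha\subseteq\kappa$ such that every $z_jV_\alpha\xi_l$, for $j\in J_\alpha$ and $l\in\mathbb N$, depends only on coordinates in $S_\alpha$. Proposition 3.2, with $m(\alpha)=n(\alpha)$, gives $b\in\prod_k I_k$ with $G_b\in\mathcal U$.

Call $j$ *private to $\alpha$* if $\alpha\in A$, $j\in J_\alpha$ and $\tau_j<\lambda_{n(\alpha)}$. Such a $j$ lies in no other $J_\beta$ with $\beta\in A$. For each $\alpha\in A$, choose symmetries $u_j$ of $Dz_j$, for the indices private to $\alpha$, so that
$$\sum_{j\text{ private to }\alpha}|\langle u_jV_\alpha\xi_l,V_\alpha\xi_l\rangle|\le2^{-n(\alpha)}\qquad(l\le n(\alpha)).\tag{1}$$
This is possible because there are only countably many such $j$, and $r_0,r_1,\dots$ tends weak\* to zero in each summand.

If $j\in J$ is private to no $\alpha$, put
$$u_j=\prod_{k\ge0:\ \lambda_k\le\tau_j}r_{b(k)}\in Dz_j.$$
This is a finite product of distinct coordinate functions. The empty product is $z_j$.

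Let $\alpha\in A\cap G_b$, and let $j\in J_\alpha$ not be private to $\alpha$. Then $j$ is private to no index, and $\tau_j\ge\lambda_{n(\alpha)}$. So $u_j$ contains the factor $r_{b(n(\alpha))}$. Since $b(n(\alpha))\notin S_\alpha$, we get $\langle u_jV_\alpha\xi_l,V_\alpha\xi_l\rangle=0$ for every $l$.

Together with (1), this shows that $u''=\sum_{j\in J}u_j$ satisfies $\Phi(u'')=0$. Take $u=u'+u''$. $\square$

**Lemma 4.3.** *Let $(e_j)$ be an orthonormal family in $H$. There is $v\in\prod_kY_{d_k}$ such that, for every $x\in\{0,1\}^{\mathbb N}$, some projection $p\in B(H)$ satisfies*
$$\Phi(p)=Q(x,v),\qquad\langle pe_j,e_j\rangle\le\tfrac12\quad\text{for all }j.$$

*Proof.* The sets $J_\alpha=\{j:V_\alpha^*e_j\ne0\}$ are countable, and all degrees are countable. By Lemma 3.1, they are pairwise disjoint for $\alpha$ in some $A\in\mathcal U$.

Apply Lemma 2.1 to $(V_\alpha^*e_j)_j$. Since $|Y_{d_k}|>\Lambda_k(d_k)$, there is $v_\alpha\in\prod_kY_{d_k}$ with $\|Q(x,v_\alpha)V_\alpha^*e_j\|^2\le1/2$ for all $x$ and $j$. Let $v(k)$ be the $\mathcal U$-almost constant value of $v_\alpha(k)$ in the finite set $Y_{d_k}$. Then
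$$p=\sum_{\alpha\in A}V_\alpha Q(x,v_\alpha)V_\alpha^*$$
satisfies $\Phi(p)=Q(x,v)$. At most one term contributes to each $\langle pe_j,e_j\rangle$, which gives the bound. $\square$

*Proof of Theorem A.* Choose a surjection $x\mapsto v_x$ from $\{0,1\}^{\mathbb N}$ onto $\prod_kY_{d_k}$. By (I), compactness and (F1), there is a pure state $\rho$ on $B(K)$ with $\rho(Q(x,v_x))=1$ for all $x$. By Lemma 4.1, $\varphi=\rho\circ\Phi$ is pure.

Suppose $\varphi$ is multiplicative on a masa $D$. With $u$ from Lemma 4.2,
$$\varphi(z)=\varphi(u)^2=0.$$
Apply Lemma 4.3 to the basis $(e_j)$ in (F2), and choose $x$ with $v_x=v$. The resulting projection satisfies $\varphi(p)=\rho(Q(x,v_x))=1$. But (F3) gives $\varphi(p)\le1/2$, a contradiction. $\square$

## 5. The separable case

### 5.1. Wide states

In this section $K=\bigoplus_{k\ge1}K_k$ is a sum of finite-dimensional spaces, with block projections $P_k$. It comes with integers
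$$\ell_k\ge2^k+\sum_{l<k}\dim K_l.\tag{2}$$
Both will be specified later. Let $N=\prod_kB(K_k)\subseteq B(K)$ and $\mathbb E(T)=\sum_kP_kTP_k$.

A projection $q=(q_k)\in N$ is *thin* if, for some $t$, we have $\operatorname{rank}q_k\le\ell_k^t$ for all $k$. Finite-rank projections in $N$ are thin, and so are finite joins of thin projections. A state on $B(K)$ is *wide* if it vanishes on all thin projections.

For $h\in N_+$ and an integer $t\ge1$, a *$t$-witness for $h$* is a subspace $L\subseteq K_k$, for some $k\ge t$, such that
$$\dim L\ge\ell_k^t,\qquad\langle h\xi,\xi\rangle\le\|\xi\|^2/t\quad(\xi\in L).$$

**Lemma 5.1.** *(a) Every wide state satisfies $\psi=\psi\circ\mathbb E$.*

*(b) Some wide state vanishes on $h\in N_+$ if and only if $h$ has a $t$-witness for every $t$.*

*Proof.* (a) Given $T$, let $q_k$ project onto the span of the spaces $P_kTK_l$ and $P_kT^*K_l$, for $l<k$. By (2), $q$ is thin. Also $(1-q)(T-\mathbb ET)(1-q)=0$. Apply (F1).

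(b) If $h$ has no $t$-witness, its spectral projection for $[0,1/t]$ is thin. Then every wide state has $\psi(h)\ge1/t$.

Conversely, suppose witnesses exist. For thin $q$ and all large $t$, a $t$-witness contains a unit vector in $\ker q$, by dimension. Take a weak\* cluster point of these vector states as $q$ and $t$ increase. It is wide and vanishes on $h$. $\square$

For $\mathcal T\subseteq N_+$, let $W(\mathcal T)$ be the compact face of wide states vanishing on $\mathcal T$. Call $\mathcal T$ a *condition* if $|\mathcal T|<\mathfrak c$ and $W(\mathcal T)\ne\emptyset$. We may always assume that a condition contains $0$ and is closed under addition.

Say that $\mathcal T$ *excludes the nonatomic part* of a masa $D$ if no $\psi\in W(\mathcal T)$ with $\psi(z)=1$ is multiplicative on $D$. Define *excludes the atomic part* in the same way, using $\psi(z)=0$.

### 5.2. Nonatomic parts

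The use of $\mathfrak d$ below follows Ketonen's construction of P-points [Ke].

**Lemma 5.2.** *Assume $\mathfrak d=\mathfrak c$. Given a condition $\mathcal T$ and a masa $D$, one can add at most one element to $\mathcal T$ to obtain a condition excluding the nonatomic part of $D$.*

*Proof.* We may suppose that some $\psi\in W(\mathcal T)$ is multiplicative on $D$ and has $\psi(z)=1$. Identify $Dz$ with $L^\infty(\Omega_{\aleph_0})$, with coordinates $r_1,r_2,\dots$. After changing signs, assume $\psi(r_i)=1$ for all $i$.

Let $E_i$ be the indicator that the first negative coordinate is the $i$-th. Put $G_t=\sum_{i\ge t}E_i$. Then $\sum_iE_i=z$. Moreover $G_t$ is the indicator of $r_1=\dots=r_{t-1}=1$, so $\psi(G_t)=1$.

For $h\in\mathcal T$ and $t\ge1$, Lemma 5.1 gives a $t$-witness $L_{h,t}$ for $h+\mathbb E(1-G_t)$. This space is finite-dimensional. So we can choose $g_h(t)$ such that, for every unit $\xi\in L_{h,t}$, the function $z\xi$ is within $1/t$ of a function depending only on coordinates below $g_h(t)$.

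Since $|\mathcal T|<\mathfrak d$, there is an increasing function $g$, with $g(i)>i$, such that for each $h$ we have $g(t)\ge g_h(t)$ for infinitely many $t$.

Let $\sigma_j$ be the unitary on $zK$ that flips coordinate $j$, extended by zero. Put
$$u=\sum_iE_ir_{g(i)}\in D,\qquad w=\sum_iE_i\sigma_{g(i)}.$$
Since $\sigma_{g(i)}$ commutes with $E_i$, both operators are self-adjoint, and
$$u^2=w^2=z,\qquad wuw=-u.$$

Suppose $g(t)\ge g_h(t)$. Let $\xi\in L_{h,t}$ be a unit vector, and let $\eta$ be the approximation to $z\xi$ chosen above. For $i\ge t$, the function $E_i\eta$ does not depend on coordinate $g(i)$. Thus $wG_t\eta=G_t\eta$. Also
$$\|\xi-G_t\eta\|\le t^{-1/2}+t^{-1}\le2t^{-1/2}.$$
It follows that $\langle(h+\mathbb E(1-w))\xi,\xi\rangle\le5t^{-1/2}$. This holds for infinitely many $t$, so $h+\mathbb E(1-w)$ has witnesses of every order. By Lemma 5.1 and compactness, $\mathcal T\cup\{\mathbb E(1-w)\}$ is a condition.

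Any state $\psi'$ in its face has $\psi'(w)=1$, so $w$ fixes its GNS vector. Hence $\psi'(u^2)=1$ and $\psi'(u)=\psi'(wuw)=-\psi'(u)$. So $\psi'$ is not multiplicative on $D$. $\square$

### 5.3. Atomic parts

Koszmider's construction uses $\mathfrak c$ projections, which is too many for Lemma 5.2. We avoid this by dividing into cases according to the following statement.

> $(\dagger)$ For every admissible $(d_k)$ and every filter base $\mathcal A$ of fewer than $\mathfrak c$ infinite subsets of $\bigsqcup_kY_{d_k}$, there is a set $S$ with $|S\cap Y_{d_k}|\le\Lambda_k(d_k)$ for all $k$, such that $S\cap A$ is infinite for every $A\in\mathcal A$.

**Case 1: $(\dagger)$ fails.** We find one condition excluding the atomic part of every masa.

Let $(d_k)$ and $\mathcal A$ witness the failure. Use the space $K$ of Section 2, with $\ell_k=d_k$. Choose distinct $x_A\in\{0,1\}^{\mathbb N}$ for $A\in\mathcal A$. Choose $v_A(k)\in A\cap Y_{d_k}$ whenever this set is nonempty. Any finitely many of the domains of the $v_A$ have infinite intersection. By (I) and Lemma 5.1,
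$$\mathcal T_0=\{1-Q(x_A,v_A):A\in\mathcal A\}$$
is a condition.

Given a masa, apply Lemma 2.1 to the vectors $(e_j)$ of (F2). Some $A\in\mathcal A$ has finite intersection with $\bigsqcup_k B_k$. Removing finitely many blocks from $Q(x_A,v_A)$ therefore gives a projection $p$ with $\langle pe_j,e_j\rangle\le1/2$ for all $j$. Every $\psi\in W(\mathcal T_0)$ has $\psi(p)=1$. By (F3), the atomic part is excluded.

**Case 2: $(\dagger)$ holds.** We choose $K$ so that any condition can be extended by one element to exclude the atomic part of a given masa.

Choose integers $a_k$ recursively, and put
$$\ell_k=\Lambda_k(a_k),\qquad n_k=\ell_k^k,\qquad K_k=\mathbb C^{n_k},\qquad d_k=12800\,k\,n_k^2.$$
For fixed $k$, these numbers are polynomials in $a_k$, whereas $|Y_{a_k}|$ grows exponentially. So we can arrange that (2) holds, that $(a_k)$ and $(d_k)$ are admissible, and that $\Lambda_k(d_k)\le|Y_{a_k}|$. By Lemma 5.1, $\mathcal T_0=\{0\}$ is a condition.

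Let $Z_k$ be a $1/(2k)$-net in the projections of $B(K_k)$, consisting of projections. By the usual volume estimate we may take
$$|Z_k|\le(1+4k)^{2n_k^2}\le|Y_{d_k}|.$$

We now apply $(\dagger)$ twice. First embed $Z_k$ in $Y_{d_k}$. Then embed the at most $\Lambda_k(d_k)$ selected points in $Y_{a_k}$, and apply $(\dagger)$ to the traces of the filter base. This yields:

> $(\ddagger)$ For every filter base of fewer than $\mathfrak c$ infinite subsets of $\bigsqcup_kZ_k$, some set $S$ with $|S\cap Z_k|\le\ell_k$ for all $k$ has infinite intersection with every member.

Fix a condition $\mathcal T$ and a masa $D$. For $h\in\mathcal T$ and $t\geq 1$, let $A_{h,t}$ be the set of $q\in\bigsqcup_k Z_k$ whose range is a $t$-witness for $h$.

These sets are infinite. Indeed, approximate the projection onto a $t'$-witness by a net point $q$. The rank is unchanged, and $\|qhq\|\le(1+\|h\|)/t'$, where $t'$ can be arbitrarily large. The sets form a filter base because $\mathcal T$ is closed under addition. Take $S$ from $(\ddagger)$. We may assume $S\subseteq A_{0,3}$.

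Define $u\in D$ by $uz=0$ and $ue_j=\varepsilon_je_j$, with independent uniform signs $\varepsilon_j$. If $q$ has rank $r$, then $\operatorname{tr}(qu)$ has mean zero and variance $\sum_j\|qe_j\|^4\le r$. So $|\operatorname{tr}(qu)|>r/2$ with probability at most $4/r$. Summed over $q\in S$, these probabilities total at most $\sum_{k\ge3}4\ell_k^{-2}<1$. Fix the signs so that
$$|\operatorname{tr}(qu)|\le\tfrac12\operatorname{rank}q\qquad(q\in S).$$

Let $q\in S$ have rank $r$, and let $\mu_1\le\dots\le\mu_r$ be the eigenvalues of $quq$ on $qK$. They lie in $[-1,1]$. For $i\le r/7$, the trace bound forces $\mu_i\le3/4$ and $\mu_{r+1-i}\ge-3/4$. The plane spanned by the two corresponding eigenvectors thus contains a unit vector $\xi$ with $|\langle u\xi,\xi\rangle|\le3/4$. These planes are orthogonal and invariant under $quq$. So $qK$ contains a subspace $L_q$ of dimension $\lfloor r/7\rfloor$ on which the compression of $u$ has norm at most $3/4$.

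For each $k$, list $S\cap Z_k$ in order of nondecreasing rank. Successively choose $L'_q\subseteq L_q$ of dimension
$$s_q=\lfloor\operatorname{rank}q/(14\ell_k)\rfloor,$$
orthogonal to $L'_{q'}$ and $uL'_{q'}$ for every earlier $q'$ in the list. This imposes at most $2(\ell_k-1)s_q$ linear constraints, while $\dim L_q\ge2\ell_ks_q$. So the choice is possible.

Let $p\in N$ project onto the closed span of all the $L'_q$. Then $\|p\,\mathbb E(u)\,p\|\le3/4$. If $q\in S\cap A_{h,t+4}$, then $L'_q$ is a $t$-witness for $h+(1-p)$. Hence $\mathcal T\cup\{1-p\}$ is a condition.

Every state in its face has $|\psi(u)|\le3/4$. Since $u^2=1-z$, this condition excludes the atomic part of $D$.

*Proof of Theorem B.* Choose $K$ and $\mathcal T_0$ according to the case that holds. There are $\mathfrak c$ masas in $B(K)$. Treat them in a recursion of length $\mathfrak c$. At each step add at most two elements, to exclude both parts of the current masa.

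Before the end, the accumulated set always has size less than $\mathfrak c$. Compactness keeps its face nonempty at limit stages and at the end. A pure state in the final face is multiplicative on no masa. $\square$

### 5.4. Nondiagonalizability is not enough

**Proposition 5.3 (ZFC).** *The pure state $\rho$ in the proof of Theorem A is nondiagonalizable, but it can be chosen to be multiplicative on a nonatomic masa of $B(K)$.*

*Proof.* Nondiagonalizability follows from Lemma 2.1 and the surjectivity of $x\mapsto v_x$.

Let $\mathbf P$ be the measure on $\Omega=\Omega_{\aleph_0}$, and let $\chi$ be a character of $L^\infty(\Omega)$. Enumerate as $(C_k)_{k\geq1}$ the cylinders given by finite initial segments. For $\chi(1_e)=0$ and $\varepsilon>0$, consider
$$\{k:\mathbf P(e\cap C_k)\le\varepsilon\,\mathbf P(C_k)\}.$$
By the Lebesgue density theorem, these sets are infinite. They form a filter base, so they lie in a free ultrafilter $\mathcal V$.

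Choose disjoint sets $J_k$ of $\dim K_k$ coordinates, all beyond the coordinates defining $C_k$. Send an orthonormal basis of $K_k$ to the functions $\mathbf P(C_k)^{-1/2}1_{C_k}r_j$, for $j\in J_k$. These functions are orthonormal. Redefine the map on an infinite $\mathcal V$-null set of blocks to obtain a unitary $U:K\to L^2(\Omega)$.

We have $\|\sum c_jr_j\|_4^4\le3(\sum|c_j|^2)^2$. With the Cauchy–Schwarz inequality, this gives
$$\lim_{k\to\mathcal V}\|P_kU^*1_eUP_k\|=0\qquad\text{whenever }\chi(1_e)=0.$$

Take $\ell_k=d_k$. By (I), Lemma 5.1(b) and compactness, we can choose $\rho$ wide, with $\rho(\sum_{k\in X}P_k)=1$ for all $X\in\mathcal V$. Lemma 5.1(a) then gives $\rho(U^*1_eU)=0$ whenever $\chi(1_e)=0$. Hence $\rho(U^*fU)=\chi(f)$ for all $f\in L^\infty(\Omega)$. $\square$

## 6. Proof of Theorem C

We use three results from [BW, §4] about a countably additive pure state $\varphi$ on a von Neumann algebra.

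1. The projections $p$ with $\varphi(p)=1$ are closed under countable meets.
2. For every $x$, one such projection satisfies $pxp=\varphi(x)p$.
3. The state is normal on every countably generated von Neumann subalgebra.

We reduce to a product of $\sigma$-finite algebras. Blecher and Labuschagne [BL] use such products to study general countably additive states.

We begin with two observations. Let $\mathcal V$ be a countably complete ultrafilter on $X$. First, every scalar function on $X$ is constant on a member of $\mathcal V$.

Second, let $(q_\alpha)_{\alpha\in X}$ be orthogonal projections that are the supports of normal states $\rho_\alpha$. Then:

**(S)** For every $x\in M$, there is $Y\in\mathcal V$ with $q_\beta xq_\alpha=0$ for all distinct $\alpha,\beta\in Y$.

Indeed, $\sum_\beta\rho_\alpha(x^*q_\beta x)<\infty$, so for each $\alpha$ only countably many $q_\beta xq_\alpha$ are nonzero. The same holds for $x^*$. The graph joining such pairs therefore has countable components. So $X$ is a countable union of sets meeting each component at most once, and one of these sets lies in $\mathcal V$.

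**Sufficiency.** Suppose $\varphi=\lim_{\mathcal V}\omega_\alpha$. On any countable subset of $M$, the state $\varphi$ agrees with one of the normal states $\omega_\alpha$. Hence it is countably additive.

Given $x$, the two observations yield $Y\in\mathcal V$ such that $p=\sum_{\alpha\in Y}e_\alpha$ satisfies $pxp=\varphi(x)p$. Any state occurring in a convex decomposition of $\varphi$ takes the value $1$ at $p$, and so agrees with $\varphi$ at $x$. Thus $\varphi$ is pure.

**Necessity.** By Zorn's lemma, write $1=\sum_{\alpha\in X}q_\alpha$, where $q_\alpha$ is the support of a normal state $\rho_\alpha$. Put $q_Y=\sum_{\alpha\in Y}q_\alpha$ and $\mu(Y)=\varphi(q_Y)$. This is a countably additive probability measure on all subsets of $X$.

The measure $\mu$ has an atom. Otherwise, repeated halving gives a map $g:X\to\{0,1\}^{\mathbb N}$ with null fibres. The projections $q_{g^{-1}(C)}$, for cylinders $C$, generate a countably generated von Neumann algebra. It contains the null projections $q_{g^{-1}(y)}$, whose sum is $1$. This contradicts result 3.

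Let $Y_0$ be an atom. The state $\varphi(q_{Y_0}\,\cdot\,q_{Y_0})/\mu(Y_0)$ is a vector state in the GNS representation of $\varphi$. By Kadison's transitivity theorem, it is conjugate to $\varphi$ by a unitary of $M$. Both the hypothesis and the conclusion are invariant under such conjugation. So we may assume that $\mu$ is given by a countably complete ultrafilter $\mathcal V$.

Let $M_0=\prod_\alpha q_\alpha Mq_\alpha$ and $E(x)=\sum_\alpha q_\alpha xq_\alpha$. By (S), $\varphi=\varphi\circ E$. The restriction $\varphi|_{M_0}$ is therefore pure, since any convex decomposition of it pulls back through $E$. It is also countably additive.

Let $\mathcal F$ be the set of projections of $M_0$ on which $\varphi$ equals $1$. Put $\rho=\lim_{\mathcal V}\rho_\alpha$. By result 1, some $e=(e_\alpha)\in\mathcal F$ minimizes $\rho$ on $\mathcal F$.

For $f\in\mathcal F$ we then have $\rho(e-e\wedge f)=0$. Countable completeness and the faithfulness of $\rho_\alpha$ on $q_\alpha Mq_\alpha$ give $e_\alpha\le f_\alpha$ for $\mathcal V$-almost all $\alpha$. Applying result 2 in $M_0$, we find that every $x\in M_0$ satisfies
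$$e_\alpha xe_\alpha=\varphi(x)e_\alpha\qquad\text{for $\mathcal V$-almost all }\alpha.\tag{3}$$

Since $\varphi(e)=1$, almost all $e_\alpha$ are nonzero. If almost all were nonminimal, we could choose proper nonzero subprojections $x_\alpha\le e_\alpha$, contradicting (3). So almost all $e_\alpha$ are minimal, and we discard the other indices. Applying (3) to $E(x)$ gives $\varphi(x)=\lim_{\mathcal V}\omega_\alpha(x)$ for every $x\in M$. $\square$
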